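\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\st}{\mathfrak{st}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\infl}{\operatorname{inf}}
\newcommand{\tH}{\widetilde H}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\stb}{\mathrm{st}}

\title[The standard $L$-function of $G_2$]{The functional equation and the poles of the standard $L$-function of $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

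\begin{document}

\begin{abstract}
Let $\pi$ be any cuspidal automorphic representation of the split group $G_2$ over a number field. We prove that its completed $L$-function of degree $7$ satisfies the functional equation, has finitely many poles and is bounded in vertical strips. The functional equation also holds for all twists by $GL_n$. The proof combines the integral of Gurevich and Segal with a transfer of $\pi$ to $GL_8$ that is controlled at every place.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An automorphic $L$-function is expected to continue meromorphically, to satisfy a functional equation, and to have finitely many poles once completed. For the standard $L$-function of $G_2$ the first integral representation, due to D.~Ginzburg \cite{Gi}, requires a Whittaker model.

N.~Gurevich and A.~Segal \cite{GuS} found an integral which unfolds to a non-unique model. It continues the partial $L$-function of every cuspidal representation with a split Fourier coefficient. Segal \cite{Se1} removed this hypothesis, allowed a twist by a character, and studied the poles to the right of the critical line \cite{Se2}. Ginzburg and J.~Hundley \cite{GH} obtained the continuation by a doubling integral.

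These works give no functional equation and no control of the left half plane. For non-generic forms, the integral has yielded a functional equation for quaternionic modular forms over $\mathbb Q$ of level one and even weight, with a non-zero $\Z^3$-coefficient \cite{CDD}. W.~T.~Gan and G.~Savin \cite{GS2} defined local $\gamma$-factors for $G_2\times GL_n$. They proved the global functional equation for representations with a suitable non-zero theta lift, under an archimedean hypothesis, and left the general case open.

A different approach is the trace formula of $PGSO_8$ twisted by triality. Gan \cite{G2} used it for the adjoint lifting from $GL_3$. T.~Du, Z.~Peng and H.~Wang \cite{DPW} state a weak transfer from $G_2$ to $PGSO_8$, which matches Satake parameters at almost all places. We do not use their result. Y.~Takanashi \cite{T} proved the local character identities, and multiplicity formulas for generic parameters coming from $PGL_3$ and $SO_4$. He also announces further work with Gan and S.~W.~Shin.

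Here we establish all the properties listed above for every cuspidal representation of the split group, with the local factors of the Langlands correspondence. We also prove the functional equation of Gan and Savin for all $\pi$ and all $n$. The main step is a transfer $\Pi$ of $\pi$ to $GL_8$ which has the correct $\gamma$-factors at every place. Our comparison of trace formulas follows the pattern of J.~Arthur \cite{A} and Shin \cite{Shin}. The control at the ramified places comes from a local projection which separates $G_2$ from the endoscopic group $SL_3$ without knowledge of the character identities for $SL_3$.

The transfer presents the $L$-function as a quotient $L(s,\Pi)/\zeta(s)$, and so leaves open the possibility of poles at the zeros of $\zeta$. These are excluded by the integral of \cite{GuS,Se1}.

We do not obtain the transfer to $GL_7$ in all cases. The last section reduces it to the non-vanishing of the $L$-function at $s=1$.

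Our proofs rely on three recent preprints. The stabilization of the twisted trace formula \cite{MW} and the classification in \cite{A} need the twisted weighted fundamental lemma, proved by C.~Halleck-Dub\'e \cite{HD}. The remaining local results needed in \cite{A} are in \cite{AGI}. The $p$-adic character identities are taken from \cite{T}.

\section{Preliminaries}

Let $k$ be a number field with ring of adeles $\A$. The letter $F$ denotes a completion of $k$. Put $L_F=W_F\times SL_2(\C)$ if $F$ is $p$-adic, and $L_F=W_F$ otherwise.

\subsection{The groups}\label{ss:groups}
Let $G$ be the split group of type $G_2$, and $\st$ the seven-dimensional representation of $\widehat G=G_2(\C)$. Let $H$ be the split group $PGSO_8$, let $\theta$ be a pinned automorphism of order $3$, and put $\tH=H\rtimes\theta$. The simple roots of $\widehat H=Spin_8(\C)$ are $\alpha_1,\dots,\alpha_4$, with $\alpha_2$ the central one.

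The proper elliptic endoscopic groups of $G$ are $PGL_3$ and $SO_4$. The elliptic endoscopic groups of $\tH$ are $G$, $SO_4$ and $SL_3$; see \cite[\S3]{G2}. All of them are split. Let $r$ be the standard representation of $Spin_8(\C)$. Its restrictions to the dual groups are as follows.
\[
\begin{array}{c|c|c|c|c}
X & G & PGL_3 & SO_4 & SL_3\\ \hline
r|_{\widehat X} & 1\oplus\st & 1\oplus1\oplus V_3\oplus V_3^\vee & 1\oplus \mathrm{Sym}^2V_2\oplus (V_2\otimes V_2') & \Ad
\end{array}
\]

\subsection{Local parameters}
Let $\phi$ be a semisimple representation of $L_F$. Write $\phi=\bigoplus\phi_i|\cdot|^{e_i}$, with $\phi_i$ irreducible and bounded on $W_F$, and $e_i\in\R$. The vector of \emph{exponents} $e(\phi)$ lists each $e_i$ with multiplicity $\dim\phi_i$, in decreasing order. We also define an invariant $\infl(\phi)$.
\begin{itemize}
\item If $F$ is $p$-adic, it is the representation $w\mapsto\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ of $W_F$.
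\item If $F=\C$ and $\phi(z)=z^\lambda\bar z^\mu$, it is the pair of multisets of eigenvalues of $\lambda$ and of $\mu$.
\item If $F=\R$ and $\phi(z)=z^\lambda\bar z^\mu$ on $\C^\times$, it is the pair of multisets of eigenvalues of $\lambda$ and of $y=e^{\pi i\lambda}\phi(j)$.
\end{itemize}
Write $\phi'\preceq\phi$ if $\infl(\phi')=\infl(\phi)$ and every initial partial sum of $e(\phi')$ is at most the corresponding sum of $e(\phi)$. This relation is transitive and compatible with direct sums. The next lemma is proved in Appendix~\ref{app:gamma}.

\begin{Lem}\label{lem:gamma}
Suppose that $\phi'\preceq\phi$.
\begin{enumerate}
\item $\gamma(s,\phi'\otimes\rho,\psi)=\gamma(s,\phi\otimes\rho,\psi)$ for every representation $\rho$ of $L_F$.
\item If all exponents of $\phi$ lie in $(-\frac12,\frac12)$, then $\phi'\simeq\phi$.
\end{enumerate}
\end{Lem}

\subsection{The $L$-function}
An irreducible representation $\pi_v$ of $G(k_v)$ has a parameter $\phi_{\pi_v}$, defined by Langlands at the archimedean places and by Gan and Savin \cite{GS1} at the finite ones. For automorphic representations $\pi$ of $G(\A)$ and $\tau$ of $GL_n(\A)$, and for $\Real s\gg0$, put
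\[
\Lambda(s,\pi\times\tau)=\prod_vL(s,(\st\circ\phi_{\pi_v})\otimes\phi_{\tau_v}).
\]
Define $\epsilon(s,\pi\times\tau)$ in the same way. Let $L^S$ denote the product over $v\notin S$. The local $\gamma$-factors attached to these parameters are those of \cite{GS2}.

\subsection{Isobaric representations}
For a unitary cuspidal representation $\mu$ of $GL_m(\A)$ put
\[
\mu[n]=\mu|\cdot|^{\frac{n-1}2}\boxplus\dots\boxplus\mu|\cdot|^{\frac{1-n}2}.
\]
A sum $\Pi=\boxplus_i\,\mu_i[n_i]$ is said to be of \emph{Arthur type}. It is \emph{generic} if all $n_i=1$. A self-dual $\mu[n]$ is symplectic if $\mu$ is symplectic and $n$ is odd, or if $\mu$ is orthogonal and $n$ is even. We call $\Pi$ \emph{orthogonal} if it is self-dual and each symplectic summand has even multiplicity. We say that $\Pi$ \emph{contains} $1$ if $\Pi=1\boxplus\Pi'$ with $\Pi'$ isobaric.

We use three theorems of Jacquet and Shalika \cite{JS} freely. An isobaric representation is determined by almost all of its Satake parameters. The exponents of $\mu_v$ lie in $(-\frac12,\frac12)$. The function $L^S(s,\mu)$ has no zero with $\Real s\ge1$.

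\subsection{Standard characters}
Let $X$ be one of the groups of \S\ref{ss:groups}, or $SO_8$, or a Levi subgroup of one of these. For an irreducible representation $\rho$ of $X(F)$, let $\phi(\rho)$ be its parameter composed with $r$. For $X=H$ this means the transfer to $GL_8$ \cite{A} of any constituent of the pullback of $\rho$ to $SO_8(F)$. The choice does not matter, since the packets of $SO_8(F)$ are stable under $H(F)$.

Let $D(X)$ be the span of the irreducible characters of $X(F)$. The characters of standard modules form a basis. Let $D(X)[\phi]$ be spanned by those whose Langlands quotient has $\phi(\rho)=\phi$. This defines a grading, which parabolic induction preserves. Put
\[
D(X)_{\preceq\phi}=\bigoplus_{\phi'\preceq\phi}D(X)[\phi'].
\]
Define $D(\tH)$ and its grading in the same way, using twisted characters.

\begin{Lem}\label{lem:standard}
The space $D(X)_{\preceq\phi}$ is spanned by the characters of the irreducible $\rho$ with $\phi(\rho)\preceq\phi$. The same holds for $\tH$. It also holds for $SO_{2m}$, $GL_N$ and twisted $GL_N$, with their standard parameters.
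\end{Lem}

\begin{proof}
The matrix relating the standard and irreducible characters is unitriangular. So it suffices to prove $\phi(\rho')\preceq\phi(\rho)$ for each constituent $\rho'$ of the standard module of $\rho$.

The Langlands exponent of $\rho'$ lies in the convex hull of the Weyl orbit of that of $\rho$ \cite[IV.4.13, XI.2.13]{BW}. Applying the weights of $r$ gives the inequalities between partial sums.

For $p$-adic $F$, the invariant $\infl$ depends only on the cuspidal support. For $G$ this follows from \cite[\S2]{GS2}, and for orthogonal groups from \cite{X}. For the other groups it follows from the case of $GL_n$. For $F=\C$ it is determined by the infinitesimal character. For $F=\R$ the parameters of $\rho$ and $\rho'$ lie in one connected component of the geometric parameter space \cite[Corollary 1.25]{ABV}. On such a component the classes of $\lambda$ and of $y$ are constant.
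\end{proof}

\subsection{Endoscopic transfer}\label{ss:transfer}
All transfer factors are Whittaker normalized. Let $D^\stb(X)\subset D(X)$ be the stable subspace, and $S_\phi$ the stable standard character of a parameter $\phi$ of $X$. If $\phi$ is not discrete, $S_\phi$ is the character of a properly induced representation. We write
\[
T_X:D^\stb(X)\to D(\tH),\qquad T_X^G:D^\stb(X)\to D(G)
\]
for the twisted and the ordinary transfer. We use the following results.

\begin{enumerate}
\item[(T1)] One has $D(\tH)=D_\el(\tH)\oplus D_\ind(\tH)$. The first summand is spanned by the characters of elliptic triples, and the second by characters induced from proper twisted Levi subspaces. Transfer commutes with induction and with unramified twists, and it preserves ellipticity. The elliptic characters of a twisted Levi subspace are spanned by transfers of stable elliptic characters of its elliptic endoscopic groups.

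For $p$-adic $F$, non-conjugate elliptic triples are orthogonal for the elliptic inner product, and so are transfers from inequivalent endoscopic data. The same statements hold for $G$. Stable tempered characters determine stable orbital integrals. See \cite{W} and \cite[I.4, IV, XI]{MW}.

\item[(T2)] Let $\phi$ be a tempered parameter of $X$. For $X=G$ or $SO_4$, the transfer $T_XS_\phi$ is a combination of twisted characters of tempered representations $\sigma$ with $\phi(\sigma)=r\circ\phi$. It is non-zero for $X=G$.

For $X=PGL_3$ or $SO_4$, with endoscopic element $s$, one has
\[
T_X^GS_\phi=\sum_\pi\tr\rho_\pi(s)\,\tr\pi .
\]
Here $\pi$ runs over the packet of $G(F)$ attached to $\phi$, and the $\rho_\pi$ are distinct irreducible representations of the component group. For $p$-adic $F$ this is the first main theorem of \cite{T}. For archimedean $F$ see \cite{Sh,Me}.

\item[(T3)] Consider a linear form on $D(\tH)$ and its restrictions to the families obtained by twisting and inducing an elliptic character. Suppose that each restriction is a Paley--Wiener function, and that all but finitely many vanish. Then the form is evaluation at a $K$-finite test function \cite{DM,HL}.
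\end{enumerate}

The identities of (T2) extend to all parameters, by induction and analytic continuation in the unramified twist. Hence the four maps in (T2) preserve the gradings.

\subsection{The Eisenstein series}
Let $E$ be an \'etale cubic algebra over $k$, and $\rho_E$ the associated two-dimensional Galois representation. The quasi-split group $Spin_8^E$ contains $G$. For a unitary Hecke character $\chi$, let $\mathcal E(g,f_s)$ be the Eisenstein series on $Spin_8^E$ attached to the normalized induction of $\chi(\det)|\det|^s$ from the Heisenberg parabolic subgroup. Put
\[
j^S(s)=L^S(s+\tfrac52,\chi)\,L^S(s+\tfrac32,\rho_E\otimes\chi)\,L^S(2s+1,\chi^2).
\]
Every cuspidal $\pi$ has a non-zero Fourier coefficient attached to some $E$ \cite[Theorem 3.1]{G1}. We fix such an $E$.

\begin{Thm}[\cite{GuS}, \cite{Se1}]\label{thm:integral}
For factorizable $\varphi\in\pi$ and $f_s$, and for $S$ large enough,
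\[
j^S(s)\int_{G(k)\backslash G(\A)}\varphi(g)\,\mathcal E(g,f_s)\,dg=L^S(s+\tfrac12,\pi\times\chi)\,d_S(s).
\]
Given $s_0$ with $\Real s_0\geq0$, the data can be chosen so that $d_S$ is holomorphic and non-zero at $s_0$.
\end{Thm}

\section{The Main Theorem}

\begin{Thm}\label{thm:main}
Let $\pi$ be an irreducible cuspidal representation of $G(\A)$.
\begin{enumerate}
\item For every unitary cuspidal representation $\tau$ of $GL_n(\A)$, the function $\Lambda(s,\pi\times\tau)$ is meromorphic on $\C$, and
\[
\Lambda(s,\pi\times\tau)=\epsilon(s,\pi\times\tau)\,\Lambda(1-s,\pi\times\tau^\vee).
\]
\item For every unitary Hecke character $\chi$, the function $\Lambda(s,\pi\times\chi)$ has finitely many poles. Away from them it is bounded in vertical strips.
\item Suppose that the representation $\Pi$ of Theorem~\ref{thm:transfer} is generic. Then all poles of $\Lambda(s,\pi\times\chi)$ lie on the lines $\Real s=0$ and $\Real s=1$. The order of the pole at $s=1$ is $m(\chi^{-1})-\delta_{\chi,1}$, where $m(\eta)$ is the multiplicity of the character $\eta$ in $\Pi$, and a negative order means a zero.
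\end{enumerate}
\end{Thm}

The theorem rests on three statements. The first carries most of the work. Its local part is in \S\ref{sec:local} and its global part in \S\ref{sec:global}.

\begin{Thm}[Transfer]\label{thm:transfer}
Let $\pi$ be an irreducible representation in the discrete spectrum of $G(\A)$. There is a unique orthogonal representation $\Pi$ of $GL_8(\A)$ of Arthur type such that
\[
1\oplus\st\circ\phi_{\pi_v}\preceq\phi_{\Pi_v}\qquad\text{for every place }v.
\]
If $\Pi$ is generic, then $1\oplus\st\circ\phi_{\pi_v}\simeq\phi_{\Pi_v}$ for every $v$.
\end{Thm}

The second describes the cases excluded from part (3). It is proved in Appendix~\ref{app:nongeneric}.

\begin{Thm}[Non-generic transfers]\label{thm:nongeneric}
Suppose that $\Pi$ is not generic. Then it is one of the following, where $\tau,\rho,\rho'$ are self-dual generic representations of $GL_2(\A)$ of Arthur type.
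\begin{enumerate}
\item[(a)] $1\boxplus\Ad(\tau)\boxplus\tau[2]$.
\item[(b)] $1\boxplus1[3]\boxplus\tau[2]$, where $\tau$ has trivial central character.
\item[(c)] $\rho[3]\boxplus\rho'$, where $\rho\boxplus\rho'=1\boxplus\Ad(\rho)$ and $\rho$ is dihedral or non-cuspidal.
\item[(d)] $1[5]\boxplus1[3]$ or $1[7]\boxplus1$.
\end{enumerate}
In particular $\Pi$ contains $1$. Moreover, for finite $v$ and unitary $\chi$, the ratio
\[
L(s,(1\oplus\st\circ\phi_{\pi_v})\otimes\chi_v)\big/L(s,\Pi_v\otimes\chi_v)
\]
is holomorphic for $\Real s\ge\frac12$.
\end{Thm}

The third is where the Rankin--Selberg integral enters. It is proved in \S\ref{sec:strip}.

\begin{Thm}[The critical strip]\label{thm:strip}
Let $\pi$ be cuspidal, $\chi$ unitary and $S$ large. In the region $\frac12\le\Real s<1$ the function $L^S(s,\pi\times\chi)$ is holomorphic, except possibly for a simple pole where $\chi^2|\cdot|^{2s-1}=1$.
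\end{Thm}

\section[Derivation of the Main Theorem]{Derivation of the Main Theorem from Theorems \ref{thm:transfer}--\ref{thm:strip}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $S$, Theorem~\ref{thm:transfer} gives
\[
L^S(s,\pi\times\tau)=L^S(s,\Pi\times\tau)/L^S(s,\tau).
\]
By Lemma~\ref{lem:gamma}, at every place
\[
\gamma(s,\Pi_v\times\tau_v,\psi_v)=\gamma(s,\tau_v,\psi_v)\,\gamma(s,(\st\circ\phi_{\pi_v})\otimes\phi_{\tau_v},\psi_v).
\]
Dividing the functional equation of $L^S(s,\Pi\times\tau)$ by that of $L^S(s,\tau)$ proves (1). It is therefore enough to locate the poles in $\Real s\ge\frac12$.

Suppose first that $\Pi$ is generic. Then the local parameters agree at all places, so
\[
\Lambda(s,\pi\times\chi)=\Lambda(s,\Pi\otimes\chi)/\Lambda(s,\chi).
\]
For $\Real s\ge1$, none of the cuspidal $L$-functions on the right has a zero. Their poles come from characters and lie on $\Real s=1$. This gives finitely many poles in that region, and the stated order at $s=1$.

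In $\frac12\le\Real s<1$ the local factors are holomorphic, because all exponents lie in $(-\frac12,\frac12)$. By Theorem~\ref{thm:strip}, after a twist of $\chi$, it remains to exclude a simple pole at $s=\frac12$ when $\chi^2=1$.

In this case $\epsilon(\frac12,\chi)=1$. We claim that $\epsilon(\frac12,\Pi\otimes\chi)=1$ as well. Each pair $\mu\boxplus\mu^\vee$ in $\Pi$ contributes $1$. The other summands are orthogonal, and they contribute $1$ by \cite[Theorem 1.5.3(b)]{A}. Hence $\Lambda(s,\pi\times\chi)$ has even order at $s=\frac12$, and a simple pole is impossible. This proves (3), and the finiteness in (2) for generic $\Pi$.

Now let $\Pi$ be non-generic. By Theorem~\ref{thm:nongeneric} we have $\Pi=1\boxplus\Pi'$, so
\[
\Lambda(s,\pi\times\chi)=\Lambda(s,\Pi'\otimes\chi)\prod_{v\in S}\frac{L(s,(\st\circ\phi_{\pi_v})\otimes\chi_v)}{L(s,\Pi'_v\otimes\chi_v)}.
\]
The first factor has finitely many poles. In $\Real s\ge\frac12$, the ratios at finite places have no poles, again by Theorem~\ref{thm:nongeneric}. A product of gamma functions has finitely many poles in a right half plane, which takes care of the archimedean places.

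In both cases $\Lambda(s,\pi\times\chi)$ is a quotient of entire functions of finite order. After multiplication by a polynomial it is entire, and hence of finite order. It decays rapidly on vertical lines far to the right. By (1) it does so far to the left too. The Phragm\'en--Lindel\"of principle completes the proof of (2).
\end{proof}

\section{The Critical Strip}\label{sec:strip}

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
For $\Real s\ge0$ the factor $j^S(s)$ is holomorphic, apart from a simple pole where $\chi^2|\cdot|^{2s}=1$. By Theorem~\ref{thm:integral} it suffices to show that $\mathcal E(g,f_s)$ is holomorphic for $0\le\Real s<\frac12$. On the line $\Real s=0$ this is Langlands' theorem for series induced from the discrete spectrum \cite[VI.2.1]{MW95}. For the open strip see \cite{Se2}. We include the argument, which applies to every unitary $\chi$.

It is enough to treat the constant term along the Borel subgroup. This is a sum of terms $M(w)f_s$, with $w$ of minimal length in its coset.

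The Heisenberg radical has nine absolute roots. The inducing exponent takes the value $2s$ on the coroot of the highest root. The other eight roots are $\alpha_2+\sum_{a\in J}\alpha_a$, for $J\subset\{1,3,4\}$, and the value there is $s+\frac32-|J|$. The sets $J$ whose roots are made negative by $w$ form a Galois-stable family, closed under taking subsets. Let $P_i$ be the permutation representation on its members of size $i$.

Sending $J$ to the sum of its subsets of size $|J|-1$ gives equivariant injections $P_3\to P_2\to P_1$. The Gindikin--Karpelevich factor of $w$ outside $S$ is
\[
\frac{L^S(s+\frac32,(P_0-P_1)\chi)\,L^S(s+\frac12,(P_1-P_2)\chi)\,L^S(s-\frac12,(P_2-P_3)\chi)\,L^S(s-\frac32,P_3\chi)}{L^S(s+\frac52,P_0\chi)},
\]
possibly multiplied by $L^S(2s,\chi^2)/L^S(2s+1,\chi^2)$.

Let $0<\Real s<\frac12$. The factors at $s+\frac32$, $s+\frac52$ and $2s+1$ are absolutely convergent Euler products. The others belong to true representations of subgroups of $S_3$. They are therefore products of Hecke $L$-functions, evaluated at points of real part less than $1$, and they have no poles.

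At a place of $S$, the operator $M(w)$ is a product of operators for groups $SL_2$. Such an operator can have a pole only if the real part of its exponent lies in $\frac12\Z_{\le0}$. None of the nine exponents has this property. Thus $M(w)f_s$ is holomorphic.
\end{proof}

\section{Local Computation}\label{sec:local}

In this section $F$ is any completion of $k$.

\begin{Lem}\label{lem:span}
The characters $S_\phi$ span $D^\stb(G)$.
\end{Lem}

\begin{proof}
For archimedean $F$ this is due to Shelstad \cite{Sh}. Let $F$ be $p$-adic. The proper Levi subgroups are $GL_2$ and a torus, so only elliptic characters need to be considered.

Let $\Theta$ be stable, elliptic and orthogonal to $S_\phi$ for all discrete $\phi$. It is orthogonal to properly induced characters. By (T1) it is also orthogonal to transfers from $PGL_3$ and $SO_4$. By (T2) and Fourier inversion on the component groups, these three kinds of characters span all tempered characters. Hence $\Theta=0$.
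\end{proof}

\begin{Lem}\label{lem:levi}
A proper twisted Levi subspace $\widetilde M$ of $\tH$ has only one elliptic endoscopic datum up to equivalence. It is the corresponding Levi subgroup of $G$.
\end{Lem}

\begin{proof}
The set of simple roots of $\widehat M$ is $\emptyset$, $\{\alpha_2\}$ or $\{\alpha_1,\alpha_3,\alpha_4\}$. A datum is given by an element $s\theta$, with $s$ in the maximal torus $\widehat T$. The centralizer of $s\theta$ in $Spin_8(\C)$ is connected by Steinberg's theorem. Its centralizer in $\widehat M$ is a Levi subgroup of that group, so it is connected too. Therefore the datum is split.

Ellipticity means $\alpha_2(s)=1$ in the second case, and $\alpha_1(s)\alpha_3(s)\alpha_4(s)=1$ in the third. In each case conjugation of $s\theta$ by $\widehat T$ moves $s$ into the center of $\widehat M$. The datum is then equivalent to the one defined by $\theta$.
\end{proof}

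\begin{Prop}\label{prop:p}
There is a linear map $p:D(\tH)\to D^\stb(G)$ with the following properties.
\begin{enumerate}
\item $pT_G$ is the identity.
\item $p$, $pT_{SO_4}$ and $pT_{SL_3}$ preserve the gradings.
\item For every parameter $\phi$ of $SL_3$, the element $pT_{SL_3}S_\phi$ is zero or is the character of a representation of $G(F)$.
\item For every $K$-finite test function $f$ on $G(F)$ there is a $K$-finite test function $\tilde f$ on $\tH(F)$ with $\Theta(\tilde f)=(p\Theta)(f)$ for all $\Theta\in D(\tH)$.
\end{enumerate}
\end{Prop}

\begin{proof}
A parameter $\phi$ of $G$ is determined by $\st\circ\phi$ \cite{Gr,La}. By (T2), the elements $T_GS_\phi$ are therefore non-zero and lie in distinct graded pieces. By Lemma~\ref{lem:span}, $T_G$ is injective. By Lemma~\ref{lem:levi} and (T1), its image is
\[
D_\ind(\tH)\oplus T_GD^\stb_\el(G).
\]

The character of an elliptic triple involves only constituents of a single representation induced from a discrete series. So $D_\el(\tH)$ is graded, and its pieces have finite dimension. Choose a graded complement $D'$ of $T_GD^\stb_\el(G)$ in $D_\el(\tH)$. If $F$ is $p$-adic, take the orthogonal complement, which is graded because distinct pieces are orthogonal. Define $p$ to be $T_G^{-1}$ on the image of $T_G$, and zero on $D'$. Then (1) holds and $p$ preserves the grading. By (T2), so does $pT_{SO_4}$.

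Let $\phi$ be a parameter of $SL_3$. If $\phi$ is discrete, then $F$ is $p$-adic. By (T1) we have $T_{SL_3}S_\phi\in D'$, and its image under $p$ is zero.

Otherwise $S_\phi$ is induced from a proper Levi subgroup $M'$ of $SL_3$. This is an elliptic endoscopic group of a proper twisted Levi subspace. Lemma~\ref{lem:levi} identifies $M'$ with a Levi subgroup of $G$. The Whittaker normalization is preserved by descent and by equivalence of data. Hence $T_{SL_3}S_\phi=T_GS_{\phi'}$, where $\phi'$ is a parameter of $G$ conjugate to $\phi$ in $Spin_8(\C)$. So $pT_{SL_3}S_\phi=S_{\phi'}$. This completes the proof of (2) and (3).

For (4), consider the form $\Theta\mapsto(p\Theta)(f)$. On a family induced from a proper twisted Levi subspace, it is a finite combination of traces of $f$ on induced families of $G(F)$. It is thus a Paley--Wiener function. The function $S_\phi(f)$ is non-zero on only finitely many families of parameters $\phi$. Since $p$ is graded, the form is non-zero on only finitely many families for $\tH$. Now apply (T3).
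\end{proof}

\section{Comparison of Trace Formulas}\label{sec:global}

\subsection{The basic identity}
Let $\pi$ be as in Theorem~\ref{thm:transfer}. Let $S$ be a large finite set of places, and let $c_v\in GL_8(\C)$, for $v\notin S$, be the image under $r$ of the Satake parameter of $\pi_v$.

We use test functions which are units of the Hecke algebras outside $S$. A subscript $c$ on the discrete part of a trace formula means that we keep only the terms whose Satake parameters map to the $c_v$, and whose archimedean infinitesimal character has the same image under $r$ as that of $\pi$. The stabilization respects this decomposition; see \cite[\S3.3]{A}, \cite[X.8]{MW} and \cite{LMW}. It gives
\begin{align*}
R_c+J_c&=S^G_c+\sum_{X=PGL_3,\,SO_4}\iota_X\,T^G_XS^X_c,\\
I^{\tH}_c&=\iota\,T_GS^G_c+\sum_{X=SL_3,\,SO_4}\tilde\iota_X\,T_XS^X_c,
\end{align*}
where all the constants are positive. Here $R_c$ is the trace on the $c$-part of the discrete spectrum of $G$, and $J_c$ collects the terms from proper Levi subgroups. The distributions $S^X_c$ are stable.

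For $f=\otimes_{v\in S}f_v$ take $\tilde f=\otimes_{v\in S}\tilde f_v$ from Proposition~\ref{prop:p}(4). By (1) of that proposition, the transfer of $\tilde f_v$ to $G$ has the same stable orbital integrals as $f_v$. Eliminating $S^G_c$, we obtain an identity of distributions on $G(k_S)$:
\begin{equation}\label{eq:basic}
\iota R_c=pI^{\tH}_c-\sum_{X=SL_3,\,SO_4}\tilde\iota_X\,pT_XS^X_c-\iota J_c+\iota\sum_{X=PGL_3,\,SO_4}\iota_X\,T^G_XS^X_c .
\end{equation}
The infinitesimal character is fixed. Under $p$ and under the transfers, only finitely many Bernstein components contribute to a given one. So at any fixed level \eqref{eq:basic} is a relation among finitely many irreducible characters, and we may compare coefficients.

Say that a sum of characters of $X(k_S)$ is \emph{bounded by} an isobaric representation $\Pi$ if its terms lie in
\[
\bigotimes_{v\in S}D(X(k_v))_{\preceq\phi_{\Pi_v}}.
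\]
By (T2) and Proposition~\ref{prop:p}(2), each of the maps applied in \eqref{eq:basic} preserves this property.

\subsection{The spectrum of $PGSO_8$}

\begin{Lem}\label{lem:packet}
Let $\rho$ belong to a local Arthur packet of the split group $SO_{2m}(F)$ with parameter $\psi$. Then the standard parameter of $\rho$ is $\preceq\phi_\psi$.
\end{Lem}

\begin{proof}
The packets of unbounded parameters are defined by induction, so we may assume that $\psi$ is bounded. We follow \cite[\S2.2]{A}.

By Lemma~\ref{lem:standard}, the twisted character of the representation of $GL_{2m}$ attached to $\psi$ is a combination of twisted standard characters with parameters $\preceq\phi_\psi$. The stable character of $\psi$ is the corresponding combination of stable standard characters. The same holds on each endoscopic group through which $\psi$ factors.

By \cite[Theorem 2.2.1]{A}, it follows that $\sum_\rho\langle s_\psi x,\rho\rangle\tr\rho$ lies in $D_{\preceq\phi_\psi}$ for every $x$ in the component group. As in \cite{A}, representations are taken up to the outer automorphism here. By Fourier inversion, the sum of the $\tr\rho$ with a given character $\langle\cdot,\rho\rangle$ lies in $D_{\preceq\phi_\psi}$. This sum has no cancellation, so Lemma~\ref{lem:standard} gives the claim.
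\end{proof}

\begin{Prop}\label{prop:H}
If $I^{\tH}_c\ne0$, then there is an orthogonal $\Pi$ of Arthur type with Satake parameters $c_v$ for almost all $v$, and $I^{\tH}_c$ is bounded by $\Pi$.
\end{Prop}

\begin{proof}
The distribution is a combination of twisted characters of constituents $\sigma$ of representations induced from unitary discrete automorphic representations $\sigma_M$ of Levi subgroups $M$ of $H$. Let
\[
M'=\prod_iGL_{m_i}\times SO_{2m}
\]
be the preimage of $M$ in $SO_8$. The pullback of $\sigma_M$ has a constituent $\sigma'$ in the discrete spectrum of $M'$ \cite[Chapter 4]{HS}. By \cite{MW89} and \cite[Theorem 1.5.2]{A}, we have $\sigma'=\bigotimes_i\mu_i[n_i]\otimes\sigma_0$, with $\sigma_0$ in the packet of an orthogonal $\Pi_0$. Put
\[
\Pi=\Pi_0\boxplus\big(\boxplus_i\,(\mu_i[n_i]\boxplus\mu_i^\vee[n_i])\big).
\]

By Lemmas~\ref{lem:packet} and~\ref{lem:standard}, every constituent of the representation induced from $\sigma'_v$ has parameter $\preceq\phi_{\Pi_v}$. Each constituent of the pullback of $\sigma_v$ is conjugate under $H(k_v)$ to one of these. Thus $\phi(\sigma_v)\preceq\phi_{\Pi_v}$. Finally, $\Pi$ is determined by $c$, so it is the same for all the terms.
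\end{proof}

\subsection{Elementary families}
Call $c$ \emph{elementary} if it agrees almost everywhere with the Satake parameters of one of the following representations, where $\tau,\tau_1,\tau_2$ are of Arthur type.
\begin{enumerate}
\item[(i)] $1\boxplus1\boxplus\tau\boxplus\tau^\vee$, with $\tau$ on $PGL_3$.
\item[(ii)] $1\boxplus\Ad(\tau_1)\boxplus(\tau_1\boxtimes\tau_2)$, with $\tau_1,\tau_2$ on $GL_2$ and $\omega_{\tau_1}\omega_{\tau_2}=1$.
\item[(iii)] $\Ad(\tau)$, with $\tau$ on $GL_3$ either non-cuspidal or having a non-trivial self-twist.
\end{enumerate}
These representations exist and have the expected parameter at every place, by \cite{GJ,R,AC}. In case (iii) the representation is one of
\[
1[5]\boxplus1[3],\qquad 1\boxplus\Ad(\tau')\boxplus\tau'\boxplus\tau'^\vee,\qquad \omega\boxplus\omega^{-1}\boxplus\tau''\boxplus\tau''^\vee ,
\]
where $\tau'$ is on $GL_2$, $\omega$ is a cubic character, and $\tau''$ is automorphically induced from a cyclic cubic field. All the representations (i)--(iii) are of Arthur type. They are orthogonal, being sums of $1[n]$ with $n$ odd, dual pairs, and transfers from $SL_2$ and $SO_4$. Each generic one has a character as a summand.

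\begin{Lem}\label{lem:exclusive}
Let $\tau$ be a unitary cuspidal representation of $GL_3(\A)$ with no non-trivial self-twist. Then the family $\Ad(c(\tau_v))$ is not elementary.
\end{Lem}

\begin{proof}
Suppose that it is the family of a representation $\Pi$ from the list.

If $\Pi$ is generic, let $\chi$ be a character occurring in it. Then $L^S(s,\Pi\otimes\chi^{-1})$ has a pole at $s=1$. But this function equals $L^S(s,\tau\times\tau^\vee\chi^{-1})/L^S(s,\chi^{-1})$, which is holomorphic there.

If $\Pi$ is not generic, then almost every $c_v$ has an eigenvalue of absolute value at least $q_v^{1/2}$. The eigenvalues of $c(\tau_v)$ have absolute values $q_v^t,1,q_v^{-t}$ with $t\geq0$. So $t\ge\frac14$, and $|\tr c(\tau_v)|\ge q_v^{1/4}-2$. This contradicts the convergence of $\sum_v|\tr c(\tau_v)|^2q_v^{-s}$ for $s>1$.
\end{proof}

\begin{Lem}\label{lem:small}
Let $X$ run over $PGL_3$, $SO_4$ and $SL_3$.
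\begin{enumerate}
\item If $c$ is elementary, attached to $\Pi$, then $J_c$ and all the $S^X_c$ are bounded by $\Pi$.
\item If $c$ is not elementary, then $J_c$, $S_c^{PGL_3}$ and $S_c^{SO_4}$ vanish. Moreover $S_c^{SL_3}$ is a sum of products $\bigotimes_{v\in S}S_{\phi_v}$ with non-negative coefficients.
\end{enumerate}
\end{Lem}

\begin{proof}
The distribution $S^X_c$ is the discrete part of the trace formula of $X$, minus transfers from elliptic tori. By \cite{LL,HS}, all of its terms are characters of constituents of restrictions to $X$ of representations of Arthur type of $GL_3$ or of $GL_2\times GL_2$. For $SL_3$, the terms other than the cuspidal spectrum come from representations as in (iii).

Both maximal Levi subgroups of $\widehat G$ are Levi subgroups of $SO_4(\C)$. So the terms of $J_c$ are constituents of induced representations with the parameters of (ii). Each of these terms is bounded by the corresponding representation in (i)--(iii), by Lemma~\ref{lem:standard}. That representation is determined by $c$.

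The only terms not yet accounted for come from cuspidal $\tau$ on $GL_3$ without self-twist. By Lemma~\ref{lem:exclusive} they are absent when $c$ is elementary. This proves (1).

If $c$ is not elementary, only these last terms survive. Then $S^{SL_3}_c$ is the trace on a part of the cuspidal spectrum, so its coefficients are non-negative. By stability it is invariant under $GL_3(k_v)$ for each $v\in S$, so the coefficients are constant on packets. Each $\tau_v$ is generic, hence is an irreducible standard module. The character of its restriction to $SL_3(k_v)$ is therefore some $S_{\phi_v}$. This proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}
The character of $\pi_S$ occurs in $R_c$ with a positive coefficient.

Suppose that $c$ is elementary, attached to $\Pi$. By Lemma~\ref{lem:small}(1) and Proposition~\ref{prop:H}, every term on the right of \eqref{eq:basic} is bounded by $\Pi$. Hence so is the character of $\pi_S$.

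Suppose that $c$ is not elementary. Then \eqref{eq:basic} reads
\[
\iota R_c+\tilde\iota_{SL_3}\,pT_{SL_3}S_c^{SL_3}=pI_c^{\tH}.
\]
By Lemma~\ref{lem:small}(2) and Proposition~\ref{prop:p}(3), the second term is a non-negative combination of irreducible characters. So $\pi_S$ occurs in $pI^{\tH}_c$. In particular $I^{\tH}_c\ne0$. Proposition~\ref{prop:H} now provides $\Pi$, and the character of $\pi_S$ is bounded by it.

In both cases Lemma~\ref{lem:standard} gives $1\oplus\st\circ\phi_{\pi_v}\preceq\phi_{\Pi_v}$ for $v\in S$. The representation $\Pi$ is determined by almost all the $c_v$. It is thus unique and independent of $S$, and enlarging $S$ gives the relation at every place. The last assertion of the theorem follows from Lemma~\ref{lem:gamma}(2). \qed

\section{Application -- The Transfer to $GL_7$}

Functoriality predicts a transfer of $\pi$ along $\st$. The main theorem turns this into a question about one value of the $L$-function.

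\begin{Thm}\label{thm:GL7}
Let $\pi$ be a cuspidal representation of $G(\A)$, with transfer $\Pi$ to $GL_8$. The following statements are equivalent.
\begin{enumerate}
\item Some automorphic representation of $GL_7(\A)$ has parameter $\st\circ\phi_{\pi_v}$ for almost all $v$.
\item $\Pi=1\boxplus\Pi'$ for an isobaric $\Pi'$.
\item Either $\Pi$ is not generic, or $L^S(s,\pi)$ does not vanish at $s=1$.
\end{enumerate}
When they hold, $\st\circ\phi_{\pi_v}\preceq\phi_{\Pi'_v}$ at every place, with equality if $\Pi$ is generic.
\end{Thm}

\begin{proof}
An automorphic representation of $GL_7(\A)$ agrees almost everywhere with an isobaric one. So (1) and (2) are equivalent. If $\Pi$ is not generic, then (2) holds by Theorem~\ref{thm:nongeneric}.

Let $\Pi$ be generic. The local factors are finite and non-zero at $s=1$. By Theorem~\ref{thm:main}(3), $L^S(s,\pi)$ vanishes there exactly when $m(1)=0$. The last assertion follows from Theorem~\ref{thm:transfer} by cancelling the summand $1$.
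\end{proof}

\begin{Remark}
We have not proved that $L^S(1,\pi)\neq0$ for every $\pi$ with generic $\Pi$. The shape of the Satake parameters cannot decide this. For $t\in PGL_3(\C)$ semisimple, $\Ad(t)$ is conjugate to an element of $r(G_2(\C))$, although $\Ad$ is irreducible. Theorem~\ref{thm:main} holds whether or not this value vanishes.
\end{Remark}

\section*{Appendices}
\appendix

\section{Proof of Lemma~\ref{lem:gamma}}\label{app:gamma}

(1) The invariant $\infl(\phi\otimes\rho)$ is determined by $\infl(\phi)$ and $\rho$. So it suffices to show that $\infl(\phi)$ determines $\gamma(s,\phi,\psi)$. For $p$-adic $F$ this is well known. For archimedean $F$ the invariant determines $\det\phi$, so we may take the standard $\psi$.

For $F=\C$, the reflection formula gives, for either sign of $a-b$,
\[
\gamma(s,z^a\bar z^b,\psi)=i^{a-b}(2\pi)^{2s+a+b-1}\,\frac{\Gamma(1-s-b)}{\Gamma(s+a)}.
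\]
A product of such factors depends only on the multisets of the $a$'s and of the $b$'s.

For $F=\R$, the character $\mathrm{sgn}^\varepsilon|\cdot|^a$ has $\lambda=a$ and $y=(-1)^\varepsilon e^{\pi ia}$. Its $\gamma$-factor is
\[
i\,(2\pi)^{s+a-1}\,\Gamma(1-s-a)\,e^{-\pi i(s+a)/2}\,\big(1-y\,e^{\pi is}\big).
\]
A product of these depends only on the multisets of the $a$'s and of the $y$'s.

It remains to consider the representation induced from $z^a\bar z^b$ with $m=a-b>0$. Here $\lambda$ has eigenvalues $a,b$, and $y$ has eigenvalues $\pm e^{\pi ia}$. The same is true of $|\cdot|^a\oplus\mathrm{sgn}^{m+1}|\cdot|^b$. Both representations have the $\gamma$-factor
\[
i^{m+1}(2\pi)^{2s+a+b-1}\,\Gamma(1-s-b)/\Gamma(s+a).
\]

(2) The exponents of $\phi'$ also lie in $(-\frac12,\frac12)$. Let $\rho$ be bounded. The poles of $L(s,\phi\otimes\rho)$ lie in $\Real s<\frac12$, and those of $L(1-s,\phi^\vee\otimes\rho^\vee)$ lie in $\Real s>\frac12$. So the former are exactly the zeros of $\gamma(s,\phi\otimes\rho,\psi)$. The same holds for $\phi'$. By (1), $L(s,\phi\otimes\rho)$ and $L(s,\phi'\otimes\rho)$ have the same poles, with the same orders.

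Let $e$ be the least exponent of $\phi\oplus\phi'$, and let $\sigma$ be bounded and irreducible. The order of the pole of $L(s,\phi\otimes\sigma^\vee)$ at $s=-e$ is the multiplicity of $\sigma|\cdot|^e$ in $\phi$, and likewise for $\phi'$. Thus $\phi$ and $\phi'$ have the same summands of exponent $e$. Remove these summands and repeat. \qed

\section{Proof of Theorem~\ref{thm:nongeneric}}\label{app:nongeneric}

\subsection{The list}
Write $\Pi=\boxplus_n\Pi_n[n]$, with each $\Pi_n$ generic and self-dual. Consider the partition of $8$ in which $n$ has multiplicity equal to the degree of $\Pi_n$. Since $\Pi$ is orthogonal, its even parts have even multiplicity.

Fix an unramified place, with residue field of order $q$. The \emph{weight} of $z\in\C^\times$ is $\log_q|z|$. The eigenvalues of each $\Pi_n$ have weights in $(-\frac12,\frac12)$. Since $c_v\in r(G_2(\C))$, its eigenvalues are $1,1$ and three pairs $z_i^{\pm1}$, and
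\begin{equation}\label{eq:rel}
z_1^{\pm1}z_2^{\pm1}z_3^{\pm1}=1\quad\text{for some choice of signs}.
\end{equation}
In particular, the largest weight is the sum of the next two. There are nine partitions to consider.

\emph{The partitions $[4^2]$ and $[2^4]$.} No eigenvalue has weight zero, so these do not occur.

\emph{The partitions $[5,1^3]$ and $[3,1^5]$.} The three largest weights are $2,1,\delta$ and $1,\delta,\delta'$ respectively, with $\delta,\delta'<\frac12$. These do not occur either.

\emph{The partitions $[7,1]$, $[5,3]$ and $[3,2^2,1]$.} The two odd parts carry characters. Their values are the only eigenvalues of weight zero, so both characters are trivial. The first two partitions give (d). For the third, let $u,u'$ be the eigenvalues of $\Pi_2$. The three pairs are represented by $q$, $uq^{1/2}$ and $u'q^{1/2}$. Comparing weights in \eqref{eq:rel} forces $uu'=1$. This is (b).

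\emph{The partition $[2^2,1^4]$.} Let $u,u'$ be the eigenvalues of $\Pi_2$. Those of $\Pi_1$ are $1,1,z,z^{-1}$. The pairs are represented by $uq^{1/2}$, $u'q^{1/2}$ and $z$. The first two must have opposite signs in \eqref{eq:rel}, so $z^{\pm1}=u/u'$. Hence $\Pi_1=1\boxplus\Ad(\Pi_2)$. This is (a).

\emph{The partition $[3^2,1^2]$.} Let $u,u'$ be the eigenvalues of $\Pi_3$. Those of $\Pi_3\boxplus\Pi_1$ are $1,1,z,z^{-1}$. The pairs are represented by $uq$, $u'q$ and $z$, and again $z^{\pm1}=u/u'$. Hence $\Pi_3\boxplus\Pi_1=1\boxplus\Ad(\Pi_3)$. If $\Pi_3$ is cuspidal, then $\Ad(\Pi_3)$ is not, so $\Pi_3$ is dihedral \cite{GJ}. This is (c).

In each of the cases (a)--(d), $\Pi$ contains $1$.

\subsection{The local factors}
Let $v$ be finite. Put $\phi=\phi_{\Pi_v}$ and $\phi'=1\oplus\st\circ\phi_{\pi_v}$, so that $\phi'\preceq\phi$. Let $U_n$ be the irreducible representation of $SL_2(\C)$ of dimension $n$.

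If $\phi$ is trivial on $SL_2(\C)$, then $\phi=\infl(\phi')$. In that case $L(s,\phi'\otimes\chi_v)/L(s,\phi\otimes\chi_v)$ is entire. This covers (c) and (d). It also covers (a) and (b), unless $\tau_v$ is a twist of the Steinberg representation by a character $\eta$. We now assume this, and note that $\eta^2=1$.

Then $\infl(\phi)$ is a sum of characters $\xi|\cdot|^m$, with $\xi\in\{1,\eta\}$ and $m\in\{0,\pm1\}$. A pole of $L(s,\phi'\otimes\chi_v)$ with $\Real s\ge\frac12$ comes from a summand $\xi|\cdot|^e\otimes U_n$ with $e+\frac{n-1}2\le-\frac12$. The only possibility is $n=1$ and $e=-1$.

In case (a) the exponents of $\phi$ have absolute value at most $\frac12$. So $\phi'$ has no such summand.

In case (b) we have
\[
e(\phi)=(1,\tfrac12,\tfrac12,0,0,-\tfrac12,-\tfrac12,-1).
\]
Suppose that $-1$ is an exponent of $\phi'$. The three largest exponents of $\phi'$ are $a+b,a,b$, with $a\ge b\ge0$. We have $a+b=1$ and $2a+b\le\frac32$, so $a=b=\frac12$. Thus $\phi_{\pi_v}$ factors through a Levi subgroup $GL_2(\C)\subset SL_3(\C)$, and
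\[
\phi'=1\oplus1\oplus\sigma|\cdot|^{1/2}\oplus\sigma^\vee|\cdot|^{-1/2}\oplus(\det\sigma)|\cdot|\oplus(\det\sigma)^{-1}|\cdot|^{-1},
\]
with $\sigma$ bounded of dimension two. The shape of $\infl(\phi')$ forces $\sigma=\xi\otimes U_2$ with $\xi\in\{1,\eta\}$. Hence $\det\sigma=1$.

So the poles of $L(s,\phi'\otimes\chi_v)$ in $\Real s\geq\frac12$ are those of $L(s-1,\chi_v)$. This is a factor of $L(s,\phi\otimes\chi_v)$, which proves the claim. \qed

\end{document}
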